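\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=black]{hyperref}

\title[Higher integrability and Alberti representations]{Higher integrability of measures on $\mathbb{R}^{d}$ with $d$ independent Alberti representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\tn}{\mathbb{P}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\spa}{\operatorname{span}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Id}{\mathrm{Id}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
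\newtheorem{proposition}[equation]{Proposition}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{notation}[equation]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}

\begin{abstract}
Bate and Orponen proved that a planar measure with two independent Alberti representations, both bounded from above, lies in $L^{2}$. They asked whether any $L^{p}$-bound survives in higher dimensions. We prove that a measure on $\R^{d}$ with $d$ such representations lies in $L^{p}_{\mathrm{loc}}$, where $p > 1$ depends only on $d$, and not on the cones. Under two-sided bounds, we obtain a reverse H\"older inequality with the same exponent. For $d \geq 3$ and cones of small aperture $\delta$ around the coordinate axes, we show that the critical exponent lies between $\frac{d}{d-1} - C\delta^{2}$ and $\frac{d}{d-1} - c\delta^{2}$. In particular, the Loomis--Whitney exponent $\frac{d}{d-1}$ fails in every dimension $d \geq 3$.
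\end{abstract}

\maketitle

\section{Introduction}

We begin with the terminology, which is that of Bate and Orponen \cite{BO}.

\begin{definition}[Cones and graphs]
For $u \in S^{d-1}$ and $0 < \theta \leq 1$, the \emph{cone} $\calC = \calC(u,\theta)$ is the set $\{x \in \R^{d} : |x \cdot u| \geq \theta|x|\}$, and $\calC^{+} := \{x : x \cdot u \geq \theta|x|\}$ is its positive half. A \emph{maximal $\calC$-graph} is a set $\gamma \subset \R^{d}$ with $\gamma - \gamma \subset \calC$ whose orthogonal projection to $\spa(u)$ is onto. Cones $\calC_{1},\ldots,\calC_{d}$ are \emph{independent}, with constant $\tau > 0$, if
\begin{equation}\label{independence}
|\det(v_{1},\ldots,v_{d})| \geq \tau, \qquad v_{j} \in \calC_{j} \cap S^{d-1}.
\end{equation}
\end{definition}

\begin{definition}[Alberti representations]
Let $(\Omega,\tn)$ be a finite measure space. Assign a maximal $\calC$-graph $\gamma(\omega)$ to each $\omega \in \Omega$, in such a way that $\omega \mapsto \calH^{1}(A \cap \gamma(\omega))$ is measurable for Borel sets $A$, and put
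\begin{displaymath}
\nu(A) := \int_{\Omega} \calH^{1}(A \cap \gamma(\omega)) \, d\tn(\omega).
\end{displaymath}
These data form an \emph{Alberti representation} of a Radon measure $\mu$ by $\calC$-graphs if $\mu \ll \nu$. The representation is \emph{bounded above} (BoA) on a Borel set if $\mu \leq K\nu$ on that set for some $K < \infty$, and \emph{bounded below} (BoB) there if $\nu \leq K\mu$. When no set is named, it is $\R^{d}$. Representations are \emph{independent} if their cones are.
\end{definition}

A measure on $\R^{d}$ with $d$ independent Alberti representations is absolutely continuous. This goes back to Alberti \cite{Al} and Alberti, Cs\"ornyei, and Preiss \cite{ACP} for $d = 2$, and follows from the work of De Philippis and Rindler \cite{DR} in general. The main theorem of \cite{BO} quantifies the planar case: BoA representations force $\mu \in L^{2}(\R^{2})$, and two-sided bounds give a reverse H\"older inequality with exponent $2$. The exponent does not depend on the cones. The proof uses the fact that two transversal graphs come close to each other in only one place, and this is not enough information when $d \geq 3$. Whether $d$ independent BoA representations imply $\mu \in L^{p}$ for some $p > 1$ is \cite[Question 1]{BO}.

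Our main result extends both parts of the planar theorem to all dimensions, again with an exponent which does not depend on the cones.

\begin{thm}\label{main}
For every $d \geq 2$ there is an exponent $p = p_{d} > 1$, depending only on $d$, with the following property. Let $\mu$ be a Radon measure on $\R^{d}$ with Alberti representations $(\Omega_{j},\tn_{j},\gamma_{j})$, $1 \leq j \leq d$, which are independent with constant $\tau$. If they are BoA, then $\mu \in L^{p}_{\mathrm{loc}}(\R^{d})$, and every ball $B$ of radius $r$ satisfies
\begin{equation}\label{LpBound}
\|\mu\|_{L^{p}(B)} \lesssim_{\tau} r^{d/p - d + 1} \prod_{j=1}^{d} \Big( \tn_{j}(\Omega_{j}) \big\|\tfrac{d\mu}{d\nu_{j}}\big\|_{L^{\infty}(\nu_{j})} \Big)^{1/d}.
\end{equation}
If they are BoA and BoB on $B(2)$ with constant $K$, then
\begin{equation}\label{reverseHolder}
\Big( \frac{1}{|B|} \int_{B} \mu^{p} \, dx \Big)^{1/p} \lesssim_{\tau,K} \frac{\mu(B)}{|B|} \qquad \text{for all balls } B \subset B(1).
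\end{equation}
\end{thm}

\subsection{Sharpness of the exponent}
For representations by axis-parallel lines, the Loomis--Whitney inequality gives $\mu \in L^{d/(d-1)}$, and no larger exponent is possible, see \cite{BO}. To measure what is lost when the lines are allowed to bend, let $e_{1},\ldots,e_{d}$ be the standard basis, and consider the cones
\begin{displaymath}
\calC_{j}^{\delta} := \{x \in \R^{d} : |x - x_{j}e_{j}| \leq \delta|x_{j}|\}, \qquad 1 \leq j \leq d.
\end{displaymath}
For $0 < \delta \leq 1/d$ they are independent, with a constant depending only on $d$.

\begin{thm}\label{narrow}
For every $d \geq 2$ there is a constant $C_{d} \geq d$ such that the following holds for $0 < \delta \leq 1/C_{d}$. If the cones in Theorem \ref{main} are $\calC_{1}^{\delta},\ldots,\calC_{d}^{\delta}$, then its conclusions are valid with
\begin{displaymath}
p = \frac{d}{d-1} - C_{d}\delta^{2}.
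\end{displaymath}
\end{thm}

In the plane no loss is needed, by \cite{BO}. In all other dimensions, the loss has the correct order of magnitude, even under two-sided bounds.

\begin{thm}\label{example}
Let $d \geq 3$ and $0 < \delta \leq 1/d$. There is a compactly supported measure $\mu$ with Alberti representations by $\calC_{j}^{\delta}$-graphs, $1 \leq j \leq d$, which are BoA on $\R^{d}$ and BoB on $B(2)$, such that
\begin{displaymath}
\mu \notin L^{p}(B(\tfrac{1}{2})) \qquad \text{for} \quad p = \frac{d}{d-1} - \frac{\delta^{2}}{9d^{2}}.
\end{displaymath}
\end{thm}

The only exponent for which \eqref{LpBound} does not involve $r$ is $d/(d-1)$. Its failure explains why Theorem \ref{main} has to be local.

\begin{cor}\label{global}
For $d \geq 3$, there is a probability measure on $\R^{d}$ which has $d$ independent BoA representations, but does not belong to $L^{p}(\R^{d})$ for any $p > 1$.
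\end{cor}

Thus, for $d \geq 3$, the answer to \cite[Question 1]{BO} is positive for $L^{p}_{\mathrm{loc}}(\R^{d})$ and negative for $L^{p}(\R^{d})$. We do not determine the best exponent in Theorem \ref{main}.

\begin{question}
For $d \geq 3$, the supremum of the exponents $p_{d}$ for which Theorem \ref{main} holds lies strictly between $1$ and $d/(d-1)$. What is its value?
\end{question}

\begin{notation}
Balls are open, $B(r) := B(0,r)$, and $|E|$ is the Lebesgue measure of $E$. Absolutely continuous measures are identified with their densities. The constants in $\lesssim$, $\sim$ and $O(\cdot)$ may always depend on $d$, and any further dependence is shown by a subscript. The heat kernel is $h_{t}(x) := (4\pi t)^{-d/2}e^{-|x|^{2}/4t}$.
\end{notation}

\subsection{Connections to multilinear Kakeya and PDEs}
Guth \cite[Theorem 7]{Gu} proved a multilinear Kakeya inequality for unit neighbourhoods of $\calC_{j}^{\delta}$-graphs, with a loss $R^{\epsilon}$ on balls of radius $R$. His argument gives $\epsilon \sim 1/\log(1/\delta)$. The proof of Theorem \ref{narrow} lowers this to $\epsilon \sim \delta^{2}$.

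\begin{cor}\label{kakeya}
Let $0 < \delta \leq 1/C_{d}$. For $1 \leq j \leq d$, let $f_{j}$ be the sum of the indicator functions of the unit neighbourhoods of $n_{j}$ maximal $\calC_{j}^{\delta}$-graphs. Then
\begin{displaymath}
\int_{B(R)} \prod_{j=1}^{d} f_{j}^{1/(d-1)} \lesssim R^{(d-1)C_{d}\delta^{2}} \prod_{j=1}^{d} n_{j}^{1/(d-1)}, \qquad R \geq 1.
\end{displaymath}
\end{cor}

As observed in \cite{BO}, the same inequality without any loss would yield $\mu \in L^{d/(d-1)}$. Theorem \ref{example} rules this out for $d \geq 3$. Both \cite{BO} and \cite{Gu} mention related work announced by Cs\"ornyei and Jones.

Alberti representations give rise to divergence-free fields with values in cones, and much is known about such fields. Serre \cite{Se} proved higher integrability of the determinant for symmetric positive matrix fields, and other cones were treated by Guerra, Rai\c{t}\u{a}, and Schrecker \cite{GRS}. De Philippis and Pigati \cite{DP} obtained planar inequalities which allow errors in the cone constraint. Arroyo-Rabasa, De Philippis, Hirsch, Rindler, and Skorobogatova \cite{ADHRS} proved $L^{p}$-bounds for measures whose polar is close to a subspace avoiding the wave cone, which here consists of the singular matrices. Bate and Weigt \cite{BW} proved $L^{p}$-bounds up to an error controlled in $L^{1}$. Most recently, Gennaioli and Rindler \cite[Theorem 1.8]{GR} used the heat flow to exclude concentration in every closed convex cone which avoids the wave cone and contains no line; see also \cite{AA,DGPR}. For BoA representations, the matrix with rows in $\calC_{1}^{+},\ldots,\calC_{d}^{+}$ is not separated from the wave cone, because its rows may have very different sizes.

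The proof of Theorem \ref{main} iterates a small gain of mass, as in the theory of $A_{\infty}$ weights. The gain comes from a known form of Allard's strong constancy lemma \cite{All,BW}. To keep the exponent independent of $\tau$, we change coordinates at every step, in the spirit of Caffarelli's work \cite{Ca} on the Monge--Amp\`ere equation. Lemma \ref{balancing} shows that suitable coordinates always exist. Theorem \ref{narrow} uses heat flow monotonicity, a method brought to the multilinear Kakeya problem by Bennett, Carbery, and Tao \cite{BCT}, and applied to PDE-constrained measures in \cite{GR,DGPR}. The quadratic dependence on $\delta$ comes from the divergence term \eqref{nullTerm}. Theorem \ref{example} is proved by lamination, a standard source of counterexamples to $L^{p}$-bounds, see for instance \cite{AFS}.

\section{Proof of the main theorem}

The estimate \eqref{LpBound} will be deduced from the following statement about vector fields.

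\begin{thm}\label{fields}
There is $\beta = \beta(d) \in (0,1)$ with the following property. Let $\calC_{1},\ldots,\calC_{d}$ satisfy \eqref{independence}, and let $S_{j} \colon \R^{d} \to \calC_{j}^{+}$ be compactly supported Lipschitz vector fields. Then, for all open sets $E \subset \R^{d}$,
\begin{displaymath}
\int_{E} \prod_{j=1}^{d} |S_{j}|^{1/d} \lesssim_{\tau} |E|^{\beta} \prod_{j=1}^{d} \big( \|S_{j}\|_{1} + \|\dv S_{j}\|_{1} \big)^{1/d}.
\end{displaymath}
\end{thm}

We prove this in Sections \ref{framesSection} and \ref{iterationSection}, in an affinely invariant form where $\tau$ plays no role. We record that \eqref{independence} for $\calC_{j} = \calC(u_{j},\theta_{j})$ implies $\theta_{j} \geq \tau$, since every unit vector is within angle $\arcsin \theta_{j}$ of $\calC_{j}$.

\subsection{Balanced frames}\label{framesSection}
A \emph{Lorentz cone} is a set $\calK \subset \R^{d}$ which has the form $\{(v^{0},v') \in \R \times \R^{d-1} : v^{0} \geq |v'|\}$ in some linear coordinates. Its \emph{Lorentz norm} is $((v^{0})^{2} - |v'|^{2})^{1/2}$, and we allow ourselves to multiply this by a positive constant. A \emph{system} is a $d$-tuple of Lorentz cones $\calK_{1},\ldots,\calK_{d}$, with Lorentz norms $N_{1},\ldots,N_{d}$, such that
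\begin{displaymath}
\det(v_{1},\ldots,v_{d}) > 0, \qquad v_{j} \in \calK_{j} \setminus \{0\}.
\end{displaymath}
We write $v \leq_{j} w$ if $w - v \in \calK_{j}$. By multilinearity,
\begin{equation}\label{monotone}
0 \leq_{j} v_{j} \leq_{j} w_{j} \text{ for all } j \quad \Longrightarrow \quad 0 \leq \det(v_{1},\ldots,v_{d}) \leq \det(w_{1},\ldots,w_{d}).
\end{equation}
A \emph{frame} is a tuple $a = (a_{1},\ldots,a_{d})$ with $a_{j} \in \operatorname{int} \calK_{j}$. If $\xi_{1},\ldots,\xi_{d}$ is the dual basis of $a$, put
\begin{displaymath}
m_{ji}(a) := \max\{|\xi_{i} \cdot v| : 0 \leq_{j} v \leq_{j} a_{j}\}.
\end{displaymath}
The frame is \emph{$R$-balanced} if $m_{ji}(a) \leq R$ for all $i,j$. This property is unchanged if all the $a_{j}$ are multiplied by the same positive number.

\begin{lemma}\label{balancing}
There is $\Lambda = \Lambda(d) \geq 1$ such that the following holds in every system. If $a$ is an $R$-balanced frame, $R \geq 1$, then there are $t_{1},\ldots,t_{d} \in [R^{1-d},1]$ for which $(t_{1}a_{1},\ldots,t_{d}a_{d})$ is $\Lambda$-balanced.
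\end{lemma}

\begin{proof}
Fix vectors $0 \leq_{j} v_{j} \leq_{j} a_{j}$, and let $A_{ji} := \xi_{i} \cdot v_{j}$. Each principal minor of $A$ has the form $\det(w_{1},\ldots,w_{d})/\det a$ with $w_{j} \in \{v_{j},a_{j}\}$, so it lies in $[0,1]$ by \eqref{monotone}. For a cycle $\sigma = (j_{1},\ldots,j_{k})$ of distinct indices, write $P_{\sigma} := A_{j_{1}j_{2}}A_{j_{2}j_{3}} \cdots A_{j_{k}j_{1}}$. We claim that $|P_{\sigma}| \lesssim 1$.

The case $k = 1$ is clear. Assume the claim for cycles shorter than $k$, and fix a set $J$ of $k$ indices. Among the cycles of length $k$ in $J$, let $\sigma$ maximise $|P_{\sigma}|$. We may assume that $|P_{\sigma}| \geq 1$. If $\sigma'$ is another such cycle, it has an edge $i \to i'$ which is not in $\sigma$. This edge, followed by the path along $\sigma$ from $i'$ to $i$, is a cycle shorter than $k$. Remove it from the directed multigraph formed by the $2k$ edges of $\sigma$ and $\sigma'$. Each vertex still has equal in-degree and out-degree, so the remaining edges split into cycles. As fewer than $2k$ edges remain, at most one of these cycles has length $k$. Hence $|P_{\sigma}P_{\sigma'}| \lesssim |P_{\sigma}|$, that is, $|P_{\sigma'}| \lesssim 1$. Now all the terms in the expansion of the minor indexed by $J$ are bounded, except possibly $\pm P_{\sigma}$. Since the minor is also bounded, the claim follows.

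A cycle uses each row of $A$ at most once, and the vectors $v_{j}$ can be chosen independently. So there is $\Lambda = \Lambda(d) \geq 1$ such that the product of the numbers $m_{ji} := m_{ji}(a)$ along any cycle is at most $\Lambda$. Define
\begin{displaymath}
\frac{1}{t_{j}} := \sup \prod_{l=1}^{k} \frac{m_{j_{l-1}j_{l}}}{\Lambda},
\end{displaymath}
where the supremum is over all sequences $j = j_{0},j_{1},\ldots,j_{k}$ with $k \geq 0$. Deleting a cycle from a sequence does not decrease the product, so $1 \leq 1/t_{j} \leq R^{d-1}$. Moreover $1/t_{j} \geq m_{ji}/(\Lambda t_{i})$. The rescaled frame therefore has coefficients $m_{ji}t_{j}/t_{i} \leq \Lambda$.
\end{proof}

From now on, \emph{balanced} means $\Lambda$-balanced. For $v = (v_{1},\ldots,v_{d}) \in \calK_{1} \times \cdots \times \calK_{d}$, set
\begin{displaymath}
N(v) := \prod_{j=1}^{d} N_{j}(v_{j})^{1/d}.
\end{displaymath}
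A system is \emph{normalised} if $e = (e_{1},\ldots,e_{d})$ is a balanced frame and $N_{j}(e_{j}) = 1$ for all $j$.

\begin{lemma}\label{amgm}
In a normalised system, there is a linear functional $\ell$ on $(\R^{d})^{d}$ with $\ell(e) = 1$, such that every $v \in \calK_{1} \times \cdots \times \calK_{d}$ satisfies
\begin{gather}
N(v) \leq \ell(v), \qquad v_{j} \leq_{j} 2d\,\ell(v)e_{j}, \qquad |v_{j}| \lesssim \ell(v), \label{amgm1} \\
|v_{j} - \ell(v)e_{j}|^{2} \lesssim \ell(v)\big(\ell(v) - N(v)\big). \label{amgm2}
\end{gather}
If moreover $\ell(v) \leq 1$ and $0 < \kappa \leq 1$, then
\begin{equation}\label{amgm3}
N(v + \kappa e) \leq N(v) + O(\kappa^{1/(2d)}).
\end{equation}
\end{lemma}

\begin{proof}
For each $j$, a Lorentz transformation provides coordinates $(v^{0},v')$ in which $\calK_{j}$ and $N_{j}$ have their standard form and $e_{j} = (1,0)$. Put $\lambda_{j}^{\pm} := v_{j}^{0} \pm |v_{j}'| \geq 0$. Then
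\begin{displaymath}
\lambda_{j}^{-}e_{j} \leq_{j} v_{j} \leq_{j} \lambda_{j}^{+}e_{j}.
\end{displaymath}
The geometric mean of the $2d$ numbers $\lambda_{j}^{\pm}$ is $N(v)$. Their arithmetic mean is linear in $v$, and we call it $\ell(v)$. Since $e$ is balanced, $0 \leq_{j} w \leq_{j} \lambda e_{j}$ implies $|w| \lesssim \lambda$, where $|w|$ is the original Euclidean norm. This gives \eqref{amgm1}, and also $|v_{j} - \lambda_{j}^{-}e_{j}| \lesssim \lambda_{j}^{+} - \lambda_{j}^{-}$.

The numbers $(\lambda_{j}^{\pm})^{1/2}$ have mean at least $N(v)^{1/2}$, hence variance at most $\ell(v) - N(v)$. So any two of the $\lambda_{j}^{\pm}$ differ by $\lesssim \ell(v)^{1/2}(\ell(v) - N(v))^{1/2}$, and \eqref{amgm2} follows. Finally, replacing $v$ by $v + \kappa e$ adds $\kappa$ to each $\lambda_{j}^{\pm}$. If $\ell(v) \leq 1$, this increases their product by $O(\kappa)$, which proves \eqref{amgm3}.
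\end{proof}

\subsection{The iteration}\label{iterationSection}
The next lemma is a variant of Allard's strong constancy lemma \cite{All}. Closely related statements are in \cite{DR} and \cite[Section 2]{BW}. A proof is included in Appendix \ref{appendix}.

\begin{lemma}\label{allard}
There is $c_{0} = c_{0}(d) \in (0,1)$ with the following property. Let the functions $\rho \geq 0$, $f_{j}$ and the vector fields $G_{j}$ be bounded and compactly supported, with
\begin{displaymath}
\partial_{j}\rho = f_{j} + \dv G_{j} \quad \text{and} \quad \|f_{j}\|_{1} \leq 1 \quad \text{for } 1 \leq j \leq d, \qquad \tfrac{1}{2} \leq \int \rho \leq 1.
\end{displaymath}
If $|U| \leq c_{0}$, then $\int_{U^{c}} \rho + \sum_{j} \|G_{j}\|_{1} \geq c_{0}$.
\end{lemma}

Let $S = (S_{1},\ldots,S_{d})$ consist of compactly supported Lipschitz fields $S_{j} \colon \R^{d} \to \calK_{j}$. We say that a frame $a$ \emph{controls} $S$ if
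\begin{displaymath}
\int S_{j} \leq_{j} a_{j} \quad \text{and} \quad \|\dv S_{j}\|_{1} \leq 1, \qquad 1 \leq j \leq d.
\end{displaymath}
For $s > 0$, define
\begin{displaymath}
\Theta(s) := \sup \frac{1}{N(a)} \int_{E} N(S(x)) \, dx.
\end{displaymath}
The supremum is over all systems, all balanced frames $a$, all $S$ controlled by $a$, and all open sets $E$ with $|E| \leq s \det a$.

If $L$ is a linear map with $\det L > 0$, we may replace $\calK_{j}$, $N_{j}$, $a_{j}$, $S_{j}$, $E$ by
\begin{displaymath}
L\calK_{j}, \quad N_{j} \circ L^{-1}, \quad La_{j}, \quad (\det L)^{-1}LS_{j} \circ L^{-1}, \quad LE
\end{displaymath}
without affecting the constraints or the quotient. So it is enough to consider normalised systems and $a = e$. In that case \eqref{amgm1} gives
\begin{equation}\label{trivial}
\int N(S) \leq \int \ell(S) \leq 1 \quad \text{and} \quad \|S_{j}\|_{1} \lesssim 1.
\end{equation}
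In particular, $\Theta \leq 1$.

\begin{proposition}\label{step}
There are $\eta \in (0,1)$ and $M \geq 2$, depending only on $d$, such that $\Theta(s) \leq (1 - \eta)\Theta(Ms)$ for $0 < s \leq c_{0}/2$.
\end{proposition}

\begin{proof}
Fix a normalised system, fields $S$ controlled by $e$, and an open set $E$ with $|E| \leq s$. We will cut $S$ into pieces adapted to $E$, show that a fixed amount of $N$-mass is lost, and find a new balanced frame for each piece.

\emph{Step 1: the pieces.} Let $M_{0} := 2 \cdot 5^{d}/c_{0}$. Let $U$ be the union of $E$ and all balls $B$ with $|E \cap B| > M_{0}s|B|$. Then $U$ is open, and $|U| \leq s + 5^{d}/M_{0} \leq c_{0}$ by the Vitali covering lemma. Put
\begin{displaymath}
r(x) := \epsilon \dist(x,U^{c}),
\end{displaymath}
where $\epsilon = \epsilon(d) \in (0,\tfrac{1}{4}]$ will be chosen in Step 2. Then $r$ is $\epsilon$-Lipschitz and $r \lesssim 1$. For $y \in U$, the ball $B(y,2r(y)/\epsilon)$ is not contained in $U$, so
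\begin{equation}\label{density}
|E \cap B(y,2r(y))| \lesssim_{\epsilon} s\, r(y)^{d}.
\end{equation}
Fix a smooth probability density $\varphi$ with compact support in $B(1)$, and let
\begin{displaymath}
k(x,y) := r(x)^{-d}\varphi\Big(\frac{y - x}{r(x)}\Big) \quad \text{for } x \in U, \qquad k(x,y) := 0 \quad \text{for } x \notin U.
\end{displaymath}
For $x \in U$, the function $k(x,\cdot)$ is a probability density supported in $U$. If $k(x,y) \neq 0$, then $\tfrac{3}{4}r(x) \leq r(y) \leq \tfrac{5}{4}r(x)$. Moreover $|\nabla_{x}k(x,y)| \lesssim r(x)^{-d-1}\mathbf{1}_{\{|x - y| \leq r(x)\}}$. For $y \in U$, the piece
\begin{displaymath}
S^{y} := k(\cdot,y)S
\end{displaymath}
is Lipschitz and supported in $B(y,2r(y))$. Since $E \subset U$ and $N$ is $1$-homogeneous,
\begin{equation}\label{decomposition}
\int_{E} N(S) = \int_{U} \int_{E} N(S^{y}(x)) \, dx \, dy.
\end{equation}
The product rule and \eqref{trivial} give
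\begin{equation}\label{divergences}
\int_{U} r(y)\|\dv S_{j}^{y}\|_{1} \, dy \lesssim \|\dv S_{j}\|_{1} + \|S_{j}\|_{1} \lesssim 1.
\end{equation}

\emph{Step 2: loss of mass.} For a bounded, compactly supported function or vector field $g$, set $\overline{g}(y) := \int k(x,y)g(x) \, dx$ for $y \in U$, and $\overline{g} := g$ on $U^{c}$. Then $\overline{g}$ is bounded and compactly supported, $\int \overline{g} = \int g$, and $\|\overline{g}\|_{1} \leq \|g\|_{1}$. Also, $\overline{S}_{j}$ takes values in $\calK_{j}$. We claim that
\begin{equation}\label{loss}
\sigma := 1 - \int_{U} N(\overline{S}) \geq 2\eta
\end{equation}
for some $\eta = \eta(d) > 0$. We may assume that $\sigma \leq \tfrac{1}{2}$.

For a test function $\psi$, let $\psi^{\sharp}(x) := \int \psi(x + r(x)z)\varphi(z) \, dz$, so that $\int \psi\overline{g} = \int \psi^{\sharp}g$. The function $\psi^{\sharp}$ is Lipschitz, and almost everywhere
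\begin{displaymath}
\nabla(\psi^{\sharp})(x) = (\nabla\psi)^{\sharp}(x) + \nabla r(x) \int z \cdot \nabla\psi(x + r(x)z)\,\varphi(z) \, dz.
\end{displaymath}
Integrate this against $S_{j}$, noting that $\nabla r = 0$ almost everywhere on $U^{c}$. The result is
\begin{equation}\label{commutator}
\dv(\overline{S}_{j} + H_{j}) = \overline{\dv S_{j}}, \qquad H_{j}(y) := \int_{U} k(x,y)\,\big(\nabla r(x) \cdot S_{j}(x)\big)\,\frac{y - x}{r(x)} \, dx.
\end{equation}
Here $H_{j}$ is bounded and compactly supported, and $\|H_{j}\|_{1} \leq \epsilon\|S_{j}\|_{1} \lesssim \epsilon$.

Let $\rho := \ell(\overline{S})$. Since $\rho \geq N(\overline{S})$ and $\int \rho \leq 1$, we have
\begin{displaymath}
\int \rho \geq \tfrac{1}{2}, \qquad \int_{U^{c}} \rho \leq \sigma, \qquad \int \big(\rho - N(\overline{S})\big) \leq \sigma.
\end{displaymath}
By \eqref{amgm2} and Cauchy--Schwarz, $\|\overline{S}_{j} - \rho e_{j}\|_{1} \lesssim \sqrt{\sigma}$. In view of \eqref{commutator}, Lemma \ref{allard} applies with $f_{j} := \overline{\dv S_{j}}$ and $G_{j} := \rho e_{j} - \overline{S}_{j} - H_{j}$. It yields $c_{0} \lesssim \sqrt{\sigma} + \epsilon$, with a constant independent of $\epsilon$. Fixing $\epsilon = \epsilon(d)$ small enough, we obtain \eqref{loss}.

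\emph{Step 3: new frames.} For $y \in U$, let
\begin{displaymath}
w(y) := \rho(y) + r(y)\sum_{j} \|\dv S_{j}^{y}\|_{1}.
\end{displaymath}
By \eqref{divergences}, $\int_{U} w \lesssim 1$. If $w(y) = 0$, then $\int \ell(S^{y}) = \rho(y) = 0$, so $S^{y} = 0$. Fix $y \in U$ with $w(y) > 0$, let $\kappa \in (0,1)$, and consider the frame
\begin{displaymath}
b := \frac{\overline{S}(y)}{w(y)} + \kappa e.
\end{displaymath}
By \eqref{amgm1}, $\kappa e_{j} \leq_{j} b_{j} \leq_{j} (2d + 1)e_{j}$. Hence $\det b \geq \kappa^{d}$ by \eqref{monotone}. Since $e$ is balanced, we also have $|v| \lesssim 1$ whenever $0 \leq_{j} v \leq_{j} b_{j}$. By Cramer's rule, $b$ is $O(\kappa^{-d})$-balanced. Lemma \ref{balancing} now gives numbers $t_{j} \leq 1$ with $t_{j} \gtrsim_{\kappa} 1$, such that the vectors $a_{j}' := t_{j}r(y)b_{j}$ form a balanced frame. This frame controls the fields
\begin{displaymath}
S_{j}' := \frac{t_{j}r(y)}{w(y)}S_{j}^{y},
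\end{displaymath}
because $\int S_{j}^{y} = \overline{S}_{j}(y)$ and $r(y)\|\dv S_{j}^{y}\|_{1} \leq w(y)$. Furthermore $\det a' \gtrsim_{\kappa} r(y)^{d}$. By \eqref{density}, the open set $E' := E \cap B(y,2r(y))$ therefore satisfies $|E'| \leq Ms\det a'$ for some $M = M(d,\kappa) \geq 2$. Consequently $\int_{E'} N(S') \leq \Theta(Ms)N(a')$. Cancelling the factors $t_{j}r(y)$ and using \eqref{amgm3}, we get
\begin{displaymath}
\int_{E} N(S^{y}) \leq \Theta(Ms)\,w(y)N(b) \leq \Theta(Ms)\Big( N(\overline{S}(y)) + O(\kappa^{1/(2d)})w(y) \Big).
\end{displaymath}
Integrating over $y \in U$, and recalling \eqref{decomposition} and \eqref{loss}, we arrive at
\begin{displaymath}
\int_{E} N(S) \leq \big(1 - 2\eta + O(\kappa^{1/(2d)})\big)\Theta(Ms).
\end{displaymath}
It remains to choose $\kappa = \kappa(d)$ so that the error term is at most $\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fields}]
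Iterating Proposition \ref{step} and using $\Theta \leq 1$, we find $\beta = \beta(d) \in (0,1)$ such that $\Theta(s) \lesssim s^{\beta}$ for all $s > 0$.

Write $\calC_{j} = \calC(u_{j},\theta_{j})$, and let $\calK_{j}$ consist of the vectors making an angle at most $\alpha_{j} := \arccos\theta_{j} + \tau/(2d)$ with $u_{j}$, together with $0$. Since $\theta_{j} \geq \tau$, we have $\tau/(2d) \leq \alpha_{j} \leq (\pi - \tau)/2$. So $\calK_{j}$ is a Lorentz cone, and its Lorentz norm $N_{j}(v) = ((v \cdot u_{j})^{2} - |v|^{2}\cos^{2}\alpha_{j})^{1/2}$ satisfies $N_{j}(v) \sim_{\tau} |v|$ on $\calC_{j}^{+}$. For unit vectors $v_{j} \in \calK_{j}$, condition \eqref{independence} gives $|\det(v_{1},\ldots,v_{d})| \geq \tau/2$. The sign is constant by connectedness. After swapping two indices if necessary, the $\calK_{j}$ form a system.

If $0 \leq_{j} v \leq_{j} u_{j}$, then $|v| \leq 1/\cos\alpha_{j}$. Hence the frame $(u_{1},\ldots,u_{d})$ is $R$-balanced with $R \lesssim_{\tau} 1$, and Lemma \ref{balancing} provides a balanced frame $a = (t_{1}u_{1},\ldots,t_{d}u_{d})$ with $t_{j} \sim_{\tau} 1$. There is $c = c(d,\tau) \in (0,1)$ such that $B(a_{j},2c) \subset \calK_{j}$ for all $j$. By homogeneity, we may assume that $\|S_{j}\|_{1} + \|\dv S_{j}\|_{1} = c$. Then $a$ controls $S$, and
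\begin{displaymath}
\int_{E} \prod_{j} |S_{j}|^{1/d} \lesssim_{\tau} \int_{E} N(S) \leq N(a)\,\Theta(|E|/\det a) \lesssim_{\tau} |E|^{\beta}. \qedhere
\end{displaymath}
\end{proof}

\subsection{BoA representations}\label{BoASection}
We first attach a vector field to each representation.

\begin{lemma}\label{heatField}
Let $\nu$ be generated by a probability space $(\Omega,\tn)$ of maximal $\calC$-graphs, where $\calC = \calC(u,\theta)$. Then $\nu(B(x,r)) \leq 2r/\theta$ for all balls, and there is a smooth field $T \colon \R^{d} \times (0,\infty) \to \calC^{+}$ such that $\partial_{t}T = \Delta T$, $\dv T = 0$, and
\begin{displaymath}
0 < \theta\,(h_{t} \ast \nu) \leq u \cdot T \leq |T| \leq h_{t} \ast \nu, \qquad |\nabla T| \leq |\nabla h_{t}| \ast \nu.
\end{displaymath}
\end{lemma}

\begin{proof}
Parametrise $\gamma(\omega)$ by $g_{\omega} \colon \R \to \R^{d}$ with $g_{\omega}(s) \cdot u = s$. This map is $\theta^{-1}$-Lipschitz, which gives the bound for $\nu(B(x,r))$, and $g_{\omega}' \in \calC^{+}$ almost everywhere.

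A maximal graph meets an open set if and only if it does so in positive length, so this is a measurable condition on $\omega$. For compact $A \subset \{x : x \cdot u = s\}$, we have $g_{\omega}(s) \in A$ if and only if $\gamma(\omega)$ meets the $1/n$-neighbourhood of $A$ for all $n$. Thus $g_{\omega}(s)$ is measurable in $\omega$ and continuous in $s$, so $g$ and $g'$ are jointly measurable. Define
\begin{displaymath}
T(x,t) := \int_{\Omega} \int_{\R} h_{t}(x - g_{\omega}(s))\,g_{\omega}'(s) \, ds \, d\tn(\omega).
\end{displaymath}
The divergence of the integrand is $-\frac{d}{ds}h_{t}(x - g_{\omega}(s))$, so $\dv T = 0$. The other claims follow from the convexity of $\calC^{+}$ and $\theta|g_{\omega}'| \leq u \cdot g_{\omega}'$.
\end{proof}

Now consider $d$ independent families $(\Omega_{j},\tn_{j},\gamma_{j})$, all of whose graphs meet a ball $B$ of radius $r$. We claim that, for $p = p_{d} := 1 + \beta$,
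\begin{equation}\label{multilinear}
\int_{B} \prod_{j=1}^{d} (h_{t} \ast \nu_{j})^{p/d} \lesssim_{\tau} r^{d - p(d-1)} \prod_{j=1}^{d} \tn_{j}(\Omega_{j})^{p/d}, \qquad 0 < t \leq r^{2}.
\end{equation}
By scaling, we may take $B = B(1)$ and $\tn_{j}(\Omega_{j}) = 1$. Let $T_{j}$ be the fields of Lemma \ref{heatField}, and put $S_{j} := \chi T_{j}(\cdot,t)$, where $\chi$ is a fixed smooth function with $\mathbf{1}_{B(1)} \leq \chi \leq \mathbf{1}_{B(2)}$. Then
\begin{displaymath}
\|S_{j}\|_{1} + \|\dv S_{j}\|_{1} \lesssim \int_{B(2)} h_{t} \ast \nu_{j} \leq \sup_{x} \nu_{j}(B(x,2)) \lesssim_{\tau} 1.
\end{displaymath}
Theorem \ref{fields}, applied to $E_{\lambda} := \{x \in B(1) : \prod_{j}(h_{t} \ast \nu_{j})(x)^{1/d} > \lambda\}$, gives $\lambda|E_{\lambda}| \lesssim_{\tau} |E_{\lambda}|^{\beta}$. So $|E_{\lambda}| \lesssim_{\tau} \lambda^{-1/(1-\beta)}$, and \eqref{multilinear} follows because $1 + \beta < 1/(1 - \beta)$.

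The rest of this section only uses that \eqref{multilinear} holds and that $p > 1$.

\begin{proof}[Proof of \eqref{LpBound}]
Restrict $\tn_{j}$ to $\Omega_{j}(B) := \{\omega : \gamma_{j}(\omega) \cap B \neq \emptyset\}$. The resulting measure $\nu_{j}^{B}$ agrees with $\nu_{j}$ on $B$. If $\mu \leq K_{j}\nu_{j}$ on $B$ for each $j$, then $h_{t} \ast (\mu|_{B}) \leq \prod_{j}(K_{j}\,h_{t} \ast \nu_{j}^{B})^{1/d}$. By \eqref{multilinear}, the functions $h_{t} \ast (\mu|_{B})$ are bounded in $L^{p}(B)$. They converge weakly to $\mu|_{B}$ as $t \to 0$, so $\mu|_{B} \in L^{p}$ and
\begin{equation}\label{localBound}
\|\mu\|_{L^{p}(B)} \lesssim_{\tau} r^{d/p - d + 1}\prod_{j=1}^{d} \big(K_{j}\,\tn_{j}(\Omega_{j}(B))\big)^{1/d}.
\end{equation}
This implies \eqref{LpBound}.
\end{proof}

\subsection{Representations with two-sided bounds}
As in \cite[Section 2.2]{BO}, the reverse H\"older inequality follows from \eqref{localBound} and a doubling property. The doubling argument below is an adaptation of the one given there.

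\begin{proof}[Proof of \eqref{reverseHolder}]
Let $B = B(x,r) \subset B(1)$, $\tau' := \tau/d$ and $\epsilon := (\tau')^{2}/5$. Put $B^{\ast} := B(x,(1 + \epsilon)r) \subset B(2)$. We claim that
\begin{equation}\label{doubling}
\mu(B^{\ast}) \lesssim_{\tau,K} \mu(B).
\end{equation}
Let $A_{j}$ be the set of those $y \in B^{\ast} \setminus B$ for which $|v \cdot (y - x)| \geq \tau'|y - x|$ for all unit vectors $v \in \calC_{j}$. These sets cover $B^{\ast} \setminus B$, by \eqref{independence} and the inequality $|\det(v_{1},\ldots,v_{d})| \leq \sum_{j} |v_{j} \cdot n|$ for unit vectors $v_{j},n$.

Let $\gamma$ be a maximal $\calC_{j}$-graph through a point $y \in A_{j}$. The sign of $v \cdot (y - x)$ is constant on $\calC_{j}^{+} \setminus \{0\}$. So one half of $\gamma$ consists of points $y + trv$ with $t \geq 0$, $|v| = 1$ and $v \cdot (y - x) \leq -\tau' r$, and every value of $t$ occurs. For $t \in [\tau'/2,\tau']$,
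\begin{displaymath}
r^{-2}|y + trv - x|^{2} \leq (1 + \epsilon)^{2} - 2t\tau' + t^{2} \leq 1 + 3\epsilon - \tfrac{3}{4}(\tau')^{2} < 1.
\end{displaymath}
Hence $\calH^{1}(\gamma \cap B) \geq \tau' r/2 \gtrsim_{\tau} \calH^{1}(\gamma \cap A_{j})$. Integration gives $\nu_{j}(A_{j}) \lesssim_{\tau} \nu_{j}(B)$, and \eqref{doubling} follows by summing over $j$.

Every graph meeting $B$ has length at least $\epsilon r$ in $B^{\ast}$. Therefore $r\,\tn_{j}(\Omega_{j}(B)) \lesssim_{\tau} \nu_{j}(B^{\ast}) \lesssim_{\tau,K} \mu(B)$. Inserting this into \eqref{localBound} proves \eqref{reverseHolder}, and with it Theorem \ref{main}.
\end{proof}

\section{The exponent for narrow cones}

In this section we prove Theorem \ref{narrow} and Corollary \ref{kakeya}. By the previous section, the theorem follows once \eqref{multilinear} is known for the cones $\calC_{j}^{\delta}$ and the stated exponent. So assume that $\tn_{j}(\Omega_{j}) = 1$ and that all graphs meet $B(1)$. Write the fields of Lemma \ref{heatField} as
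\begin{displaymath}
T_{j} = \rho_{j}(e_{j} + w_{j}), \qquad \rho_{j} \sim h_{t} \ast \nu_{j}, \quad w_{j} \perp e_{j}, \quad |w_{j}| \leq \delta.
\end{displaymath}
Let $\lambda = \lambda(d) \geq 2d$ be a large constant, assume that $\delta \leq \lambda^{-2}$, and set
\begin{displaymath}
b := \frac{1}{d-1}, \qquad \epsilon := \lambda^{2}\delta^{2}, \qquad \alpha := (1 - \epsilon)b, \qquad F := \prod_{j=1}^{d} \rho_{j}^{\alpha}\,e^{-\lambda|w_{j}|^{2}/2}.
\end{displaymath}

\begin{lemma}\label{supersolution}
If $\lambda$ is large enough, depending only on $d$, then
\begin{displaymath}
(\partial_{t} - \Delta)F + 2b(1 - \epsilon)^{2}\sum_{k=1}^{d} \dv\Big(\frac{F}{\rho_{k}}\,\partial_{k}T_{k}\Big) \geq 0.
\end{displaymath}
\end{lemma}

\begin{proof}
Write $L := \partial_{t} - \Delta$, and
\begin{displaymath}
X_{j} := \nabla\log\rho_{j}, \quad |X|^{2} := \sum_{j}|X_{j}|^{2}, \quad P := b\sum_{j}X_{j}, \quad W^{2} := \sum_{j}|\nabla w_{j}|^{2}.
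\end{displaymath}
Both $\rho_{j}$ and $\rho_{j}w_{j}$ solve the heat equation. Hence $L\log\rho_{j} = |X_{j}|^{2}$ and $Lw_{j} = 2(X_{j} \cdot \nabla)w_{j}$. It follows that
\begin{displaymath}
L\log F = \alpha|X|^{2} + \lambda W^{2} + O(\lambda\delta|X|W), \qquad \nabla\log F = (1 - \epsilon)P + O(\lambda\delta W).
\end{displaymath}
Since $LF/F = L\log F - |\nabla\log F|^{2}$, we get
\begin{equation}\label{LF}
\frac{LF}{F} = (1 - \epsilon)^{2}\big(b|X|^{2} - |P|^{2}\big) + \epsilon\alpha|X|^{2} + \lambda W^{2} + O(\lambda\delta|X|W + \lambda^{2}\delta^{2}W^{2}).
\end{equation}

Next, let $Y_{k} := P - X_{k}$. Denote components by a second index, and put
\begin{displaymath}
z_{k} := X_{kk}, \qquad Z^{2} := \sum_{i \neq k} Y_{ki}^{2},
\end{displaymath}
where the sum is over all pairs of distinct indices. We have $\sum_{k}Y_{k} = P$, so $|X|^{2} = (d - 2)|P|^{2} + \sum_{k}|Y_{k}|^{2}$. Using also $P_{k} = Y_{kk} + z_{k}$, we obtain
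\begin{equation}\label{quadratic}
b|X|^{2} - |P|^{2} = b\Big(\sum_{k}|Y_{k}|^{2} - |P|^{2}\Big) = b\Big(Z^{2} - |z|^{2} - 2\sum_{k}Y_{kk}z_{k}\Big).
\end{equation}
There are two bounds for $z$. The identity $z_{k} = \sum_{i \neq k}Y_{ik}$ gives $|z| \lesssim Z$. The equation $\dv T_{k} = 0$ reads $z_{k} = -w_{k} \cdot X_{k} - \dv w_{k}$, and gives $|z| \lesssim \delta|X| + W$.

The purpose of the divergence terms is to cancel the last sum in \eqref{quadratic}. As $\partial_{k}T_{k}$ is divergence-free,
\begin{equation}\label{nullTerm}
\begin{split}
\frac{1}{F}\dv\Big(\frac{F}{\rho_{k}}\,\partial_{k}T_{k}\Big) &= (\nabla\log F - X_{k}) \cdot \big(z_{k}e_{k} + z_{k}w_{k} + \partial_{k}w_{k}\big) \\
&= Y_{kk}z_{k} + O\big(Z(\delta Z + W) + (\epsilon|X| + \lambda\delta W)(Z + W)\big).
\end{split}
\end{equation}
Here we used $\nabla\log F - X_{k} = Y_{k} + O(\epsilon|X| + \lambda\delta W)$, and the fact that $z_{k}w_{k} + \partial_{k}w_{k}$ is orthogonal to $e_{k}$, so that it only pairs with the off-diagonal components of $Y_{k}$.

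Put $J := \sqrt{\epsilon}\,|X| = \lambda\delta|X|$, and note that $\lambda\delta \leq 1/\lambda$ and $\epsilon \leq 1/2$. By \eqref{LF}--\eqref{nullTerm} and the second bound for $z$, the expression in the lemma, divided by $F$, is at least $\frac{b}{4}(Z^{2} + J^{2}) + \lambda W^{2} - O(\mathcal{E})$, where
\begin{align*}
\mathcal{E} &:= \lambda^{-2}J^{2} + W^{2} + JW + \delta Z^{2} + ZW + \lambda^{-1}(J + W)(Z + W) \\
&\phantom{:}\lesssim \lambda^{-1/2}(Z^{2} + J^{2} + \lambda W^{2}).
\end{align*}
For large $\lambda$, the positive terms dominate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{narrow}]
Lemma \ref{supersolution} says that $\partial_{t}F \geq \dv V$ for a smooth field $V$ with $|V| \lesssim F\sum_{j}|\nabla T_{j}|/\rho_{j}$. To integrate this inequality, we need decay at infinity. Fix $t_{0} \in (0,1]$, and let $t \in [t_{0},1]$. From $\nu_{j}(B(x,r)) \lesssim r$ we get
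\begin{displaymath}
\int |x - y|^{m}h_{t}(x - y) \, d\nu_{j}(y) \lesssim_{m,t_{0}} 1, \qquad m \geq 0.
\end{displaymath}
Thus $\rho_{j} \lesssim_{t_{0}} 1$, and H\"older's inequality gives $|\nabla T_{j}| \leq |\nabla h_{t}| \ast \nu_{j} \lesssim_{t_{0}} \rho_{j}^{1 - \alpha/2}$. Therefore
\begin{displaymath}
F + |V| \lesssim_{t_{0}} \prod_{j}\rho_{j}^{\alpha/2}.
\end{displaymath}
All graphs meet $B(1)$, so $\spt\nu_{j} \subset \{y : |y - y_{j}e_{j}| \leq \delta|y| + 2\}$. If $|x| \geq 40$ and $j$ minimises $|x_{j}|$, then $|x - x_{j}e_{j}| \geq |x|/\sqrt{2}$. As $\delta \leq 1/10$, this implies $\dist(x,\spt\nu_{j}) \geq |x|/2$. The identity $h_{t}(y) = 2^{d/2}e^{-|y|^{2}/8t}h_{2t}(y)$ now shows that $\prod_{j}\rho_{j}(x,t) \lesssim_{t_{0}} e^{-|x|^{2}/32}$ on $\R^{d}$.

Hence $F$ and $V$ have Gaussian decay, uniformly for $t \in [t_{0},1]$. The case $t_{0} = 1$ gives $\int F(x,1) \, dx \lesssim 1$. Integrating $\partial_{t}F \geq \dv V$ over $\R^{d} \times [t_{0},1]$, and noting that $\lambda|w_{j}|^{2} \leq 1$, we conclude that
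\begin{displaymath}
\int_{\R^{d}} \prod_{j}(h_{t_{0}} \ast \nu_{j})^{\alpha} \lesssim \int F(x,t_{0}) \, dx \leq \int F(x,1) \, dx \lesssim 1.
\end{displaymath}
This is \eqref{multilinear} with $p = d\alpha = \frac{d}{d-1} - C_{d}\delta^{2} > 1$, where $C_{d} := \lambda^{2}d/(d-1)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{kakeya}]
Discard the graphs which miss $B(R + 2)$, and let $\tn_{j}$ be the counting measure on the remaining graphs of the $j$th family. Then $f_{j} \lesssim h_{1} \ast \nu_{j}$ and $f_{j} \leq n_{j}$ on $B(R)$. So $f_{j}^{b} \lesssim n_{j}^{b - \alpha}(h_{1} \ast \nu_{j})^{\alpha}$ there. Now apply \eqref{multilinear} with $p = d\alpha$, $t = 1$ and $r = R + 2$.
\end{proof}

\section{Sharpness of the quadratic loss}

This section contains the proofs of Theorem \ref{example} and Corollary \ref{global}. Fix $d \geq 3$, $0 < \delta \leq 1/d$, and $p := \frac{d}{d-1} - \frac{\delta^{2}}{9d^{2}}$. The rows of a $d \times d$ matrix $A$ are denoted by $A_{j}$. For a constant $K > 1$ to be chosen below, consider the open convex cone
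\begin{displaymath}
\calU := \{A : |A_{j} - A_{jj}e_{j}| < \delta A_{jj} \text{ and } A_{ii} < KA_{jj} \text{ for all } i,j\}.
\end{displaymath}
A \emph{competitor} for $A \in \calU$ is a smooth map $T \colon \R^{d} \to \calU$ with divergence-free rows, such that $T - A$ has compact support in $Q := (0,1)^{d}$. Define
\begin{displaymath}
\Phi(A) := \sup\Big\{ \int_{Q} T_{11}^{p} : T \text{ is a competitor for } A \Big\} \in (0,\infty].
\end{displaymath}
Clearly $\Phi(sA) = s^{p}\Phi(A)$ for $s > 0$. The following lamination lemma is standard.

\begin{lemma}\label{lamination}
Let $A',A'' \in \calU$ with $\det(A' - A'') = 0$, and let $A = \lambda A' + (1 - \lambda)A''$ with $0 < \lambda < 1$. Then $\Phi(A) \geq \lambda\Phi(A') + (1 - \lambda)\Phi(A'')$.
\end{lemma}

\begin{proof}
Let $D := A' - A''$, and let $\xi$ be a unit vector orthogonal to all rows of $D$. For $\psi \in C_{c}^{\infty}(Q)$, the fields
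\begin{displaymath}
T_{j} := A_{j} + (\xi \cdot \nabla\psi)D_{j} - (D_{j} \cdot \nabla\psi)\xi
\end{displaymath}
are divergence-free. Fix a small $\epsilon > 0$. Let $H$ be smooth and $1$-periodic with $-\lambda \leq H' \leq 1 - \lambda$, such that $H'$ equals $1 - \lambda$ and $-\lambda$ on intervals of lengths $\lambda - \epsilon$ and $1 - \lambda - \epsilon$, respectively. Let $\chi \in C_{c}^{\infty}(Q)$, $0 \leq \chi \leq 1$, equal $1$ on an open cube $Q'$ of measure $1 - \epsilon$. For $\psi(x) := n^{-1}\chi(x)H(n\xi \cdot x)$ we get
\begin{displaymath}
T(x) = A + \chi(x)H'(n\xi \cdot x)D + O_{\chi,H,D}(1/n),
\end{displaymath}
and the error vanishes on $Q'$. The segment $[A',A'']$ is a compact subset of $\calU$. So, for large $n$, the map $T$ is a competitor for $A$ which equals $A'$ and $A''$ on disjoint open sets of measure at least $\lambda - 3\epsilon$ and $1 - \lambda - 3\epsilon$. Fill these sets, up to measure $\epsilon$, by finitely many disjoint cubes, and replace $T$ in each cube by a rescaled competitor for $A'$ or $A''$. Taking suprema and letting $\epsilon \to 0$ proves the lemma.
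\end{proof}

\begin{proposition}\label{infinite}
If $K = K(d,\delta)$ is large enough, then $\Phi(\Id) = \infty$.
\end{proposition}

\begin{proof}
We first split $\Id$ into two matrices of larger determinant, and then return to a multiple of $\Id$ by splittings which almost preserve the average of $(\det A)^{1/(d-1)}$.

For $\sigma = \pm\delta/3$, let $A^{\sigma}$ be the matrix with rows
\begin{displaymath}
e_{1} + \sigma e_{2}, \quad e_{2} - \sigma e_{1}, \quad e_{3}, \quad \ldots, \quad e_{d}.
\end{displaymath}
Then $\Id = \frac{1}{2}(A^{\sigma} + A^{-\sigma})$. The difference $A^{\sigma} - A^{-\sigma}$ has rank $2$, so it is singular. This is the only place where $d \geq 3$ is used.

Fix a small $\kappa \in (0,1)$. Given a matrix $A$, an index $k$, a number $s \geq 2$, and a vector $v \in \spa\{A_{j} : j \neq k\}$, let $\lambda(s) := (1 - \kappa)/(s - \kappa) \leq 1/2$, and define
\begin{align*}
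A_{k}' &:= A_{k} + v, & A_{j}' &:= sA_{j} \quad (j \neq k), \\
A_{k}'' &:= A_{k} - \tfrac{\lambda(s)}{1 - \lambda(s)}v, & A_{j}'' &:= \kappa A_{j} \quad (j \neq k).
\end{align*}
Then $A = \lambda(s)A' + (1 - \lambda(s))A''$. The matrix $A' - A''$ is singular, because all its rows lie in $\spa\{A_{j} : j \neq k\}$. Starting from $A^{\sigma}$, we perform this splitting for $k = 1,\ldots,d$, always continuing with $A'$.
\begin{itemize}
\item For $k = 1$, take $s = s_{1} := 2(1 + \sigma^{2})$ and $v = -\sigma(e_{2} - \sigma e_{1})$. The first two rows become $(1 + \sigma^{2})e_{1}$ and $s_{1}(e_{2} - \sigma e_{1})$.
\item For $k = 2$, take $s = 2$ and $v = s_{1}\sigma e_{1}$. The matrix becomes diagonal.
\item For $k = 3,\ldots,d$, take $s = 2$ and $v = 0$.
\end{itemize}
The final matrix is $2^{d-1}(1 + \sigma^{2})\Id$. Every matrix $A$ which occurs, including the matrices $A''$, has positive diagonal entries and satisfies
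\begin{displaymath}
|A_{j} - A_{jj}e_{j}| \leq \frac{2|\sigma|}{1 - \sigma^{2}}A_{jj} < \delta A_{jj}.
\end{displaymath}
There are finitely many of these matrices, and they do not depend on $K$. So they all lie in $\calU$ if $K$ is large enough in terms of $d,\delta,\kappa$. Lemma \ref{lamination} then gives
\begin{displaymath}
\Phi(\Id) \geq \lambda(s_{1})\lambda(2)^{d-1}\big(2^{d-1}(1 + \sigma^{2})\big)^{p}\,\Phi(\Id).
\end{displaymath}
Write $\zeta := \log_{2}(1 + \sigma^{2}) \in [\delta^{2}/9,1]$. As $\kappa \to 0$, the factor on the right tends to $2^{p(d - 1 + \zeta) - (d + \zeta)}$. This exceeds $1$, because
\begin{displaymath}
\frac{d + \zeta}{d - 1 + \zeta} = \frac{d}{d-1} - \frac{\zeta}{(d-1)(d - 1 + \zeta)} < p.
\end{displaymath}
Choose $\kappa$ so that the factor exceeds $1$, and then choose $K$. Since $\Phi(\Id) > 0$, it must be infinite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{example}]
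Let $I_{1},I_{2},\ldots$ be disjoint open subintervals of $(0,\frac{1}{2d})$, and let $Q_{n} := I_{n}^{d} \subset B(\frac{1}{2})$. By Proposition \ref{infinite}, we can define $T$ on $Q_{n}$ as a rescaled competitor for $\Id$ with $\int_{Q_{n}} T_{11}^{p} \geq 1$. Put $T := \Id$ outside the cubes, and
\begin{displaymath}
\mu := T_{11}\mathbf{1}_{[-2,2]^{d}} \, dx.
\end{displaymath}
Then $\mu \notin L^{p}(B(\frac{1}{2}))$.

Fix $j$, let $\Omega_{j} := e_{j}^{\perp} \cap [-2,2]^{d}$, and let $\tn_{j}$ be $(d-1)$-dimensional Lebesgue measure on $\Omega_{j}$. The columns $Q_{n} + \R e_{j}$ are pairwise disjoint. In each of them, $T_{j}$ is smooth and equals $e_{j}$ outside a compact subset of $Q_{n}$. For $\omega \in \Omega_{j}$ in one of the columns, let $g_{\omega}$ solve
\begin{displaymath}
g_{\omega}'(s) = \frac{T_{j}}{T_{jj}}(g_{\omega}(s)), \qquad g_{\omega}(0) = \omega.
\end{displaymath}
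This curve is defined for all $s \in \R$ and stays in its column. For the other $\omega \in \Omega_{j}$, let $g_{\omega}(s) := \omega + se_{j}$. In both cases $\gamma_{j}(\omega) := g_{\omega}(\R)$ is a maximal $\calC_{j}^{\delta}$-graph.

With $x_{j}$ as the time variable, $\dv T_{j} = 0$ is the continuity equation for the density $T_{jj}$ along this flow. Applying it in each column, we see that $\omega \mapsto g_{\omega}(s)$ pushes $\tn_{j}$ forward to $T_{jj}\,\calH^{d-1}|_{\Omega_{j} + se_{j}}$. Since $|g_{\omega}'| = |T_{j}|/T_{jj}$, it follows that
\begin{displaymath}
\nu_{j} = |T_{j}|\,\mathbf{1}_{\Omega_{j} + \R e_{j}} \, dx.
\end{displaymath}
Finally, $T$ takes values in $\calU$, so $(2K)^{-1} \leq T_{11}/|T_{j}| \leq K$. Hence $\mu \leq K\nu_{j}$ on $\R^{d}$, which also shows that $\mu$ is finite, and $\nu_{j} \leq 2K\mu$ on $B(2)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{global}]
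Let $f$ be the density of the measure just constructed, and let $q := d/(d-1)$. Since $f$ has bounded support and $f \notin L^{p}$, where $p < q$, we have $\sup_{\lambda > 0} \lambda^{q}|\{f > \lambda\}| = \infty$. For $k \geq 1$ and $R > 0$, put
\begin{displaymath}
f_{k,R}(x) := 2^{-k}R^{1-d}f(x/R).
\end{displaymath}
The triples $(\Omega_{j},2^{-k}\tn_{j},R\gamma_{j})$ are BoA representations of $f_{k,R}$ with constant $K$. Writing $\lambda := 2^{k^{2} + k}R^{d-1}$, we have
\begin{displaymath}
|\{f_{k,R} > 2^{k^{2}}\}| = 2^{-q(k^{2} + k)}\lambda^{q}|\{f > \lambda\}|.
\end{displaymath}
So we can find $R_{k} > 0$ and a Borel set $E_{k} \subset \{f_{k,R_{k}} > 2^{k^{2}}\}$ with $|E_{k}| = 2^{-k^{2} - k}$. Let $\mu := \sum_{k \geq 1} 2^{k^{2}}\mathbf{1}_{E_{k}} \, dx$. This is a probability measure, and the disjoint unions over $k$ of the triples above give $d$ independent BoA representations of it. For every $s > 1$, we have $\int \mu^{s} \geq \sup_{k} 2^{(s-1)k^{2} - k} = \infty$.
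\end{proof}

\appendix

\section{The constancy lemma}\label{appendix}

\begin{proof}[Proof of Lemma \ref{allard}]
Suppose that the conclusion fails for some $c_{0} \in (0,1)$. The implicit constants below do not depend on $c_{0}$.

We first localise. Let $(\chi_{n})$ be a smooth partition of unity, with each $\chi_{n} \geq 0$ supported in a unit ball and $\sum_{n}|\nabla\chi_{n}| \lesssim 1$. Then
\begin{displaymath}
\partial_{j}(\chi_{n}\rho) = f_{j,n} + \dv(\chi_{n}G_{j}), \qquad f_{j,n} := \chi_{n}f_{j} + \rho\,\partial_{j}\chi_{n} - G_{j} \cdot \nabla\chi_{n},
\end{displaymath}
and $\sum_{j,n}\|f_{j,n}\|_{1} \lesssim 1$. Since $\int \rho \geq 1/2$, there is an index $n$ such that $m := \int \chi_{n}\rho > 0$ and
\begin{displaymath}
\sum_{j}\|f_{j,n}\|_{1} + \frac{1}{c_{0}}\Big( \int_{U^{c}} \chi_{n}\rho + \sum_{j}\|\chi_{n}G_{j}\|_{1} \Big) \lesssim m.
\end{displaymath}
After dividing by $m$ and translating, we may therefore assume that $\rho$, $f_{j}$, $G_{j}$ are supported in $B(1)$, and
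\begin{equation}\label{localised}
\int \rho = 1, \qquad \|f_{j}\|_{1} \lesssim 1, \qquad \int_{U^{c}} \rho + \sum_{j}\|G_{j}\|_{1} \lesssim c_{0}.
\end{equation}

Let $\Gamma$ be the fundamental solution of the Laplacian. Then $\rho = \sum_{j}\partial_{j}\Gamma \ast \partial_{j}\rho = g + b$, where
\begin{displaymath}
g := \sum_{j}\partial_{j}\Gamma \ast f_{j} \quad \text{and} \quad b := \sum_{i,j}\partial_{i}\partial_{j}\Gamma \ast G_{ji}.
\end{displaymath}
Young's inequality gives $\|g\|_{L^{1 + 1/d}(B(2))} \lesssim 1$. The Calder\'on--Zygmund theorem gives $|\{|b| > \lambda\}| \lesssim c_{0}/\lambda$ for $\lambda > 0$. Fix a smooth $\chi$ with $\mathbf{1}_{B(1)} \leq \chi \leq \mathbf{1}_{B(2)}$. The functions $\partial_{i}\partial_{j}\Gamma \ast \chi$ are bounded, so $|\int \chi b| \lesssim c_{0}$. Hence $\int \chi g \geq 1/2$ if $c_{0}$ is small.

By H\"older's inequality, there is now $c_{1} = c_{1}(d) > 0$ such that $g > 2c_{1}$ on a set of measure at least $2c_{1}$. If $c_{0}$ is small, the set $U \cup \{|b| > c_{1}\}$ has measure at most $c_{1}$. Thus $\rho \geq c_{1}$ on a subset of $U^{c}$ of measure at least $c_{1}$. By \eqref{localised}, $c_{1}^{2} \lesssim c_{0}$, which is false for $c_{0} = c_{0}(d)$ small enough.
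\end{proof}

\end{document}
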